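\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Plane Curves with Nodes and Cusps]
{Existence of Plane Curves with Prescribed\\ Numbers of Nodes and Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\pp}{{\mathbf P^2}}
\newcommand{\pl}{{\mathbf P^1}}
\newcommand{\cc}{\mathbf C}
\newcommand{\rr}{\mathbf R}
\newcommand{\zz}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}

\begin{document}
\begin{abstract}
We show that Pl\"ucker's formulas and the count of constants are, up to an
additive constant, the only obstructions to the existence of a $T$-smooth
irreducible plane curve of degree $d$ with $\delta$ nodes and $\kappa$ cusps,
provided that neither the curve nor its dual has nearly the extreme number of
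cusps. For $\kappa\leq 4d-O(\sqrt d)$ we solve the existence problem exactly.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Severi \cite{Severi}, there is an irreducible complex plane
curve of degree $d$ with $\delta$ nodes and no other singularities exactly when
$0\leq\delta\leq(d-1)(d-2)/2$. No such answer is known when the curve is also
to have $\kappa$ ordinary cusps. Pl\"ucker's formulas attach to a triple
$(d,\delta,\kappa)$ of nonnegative integers, with $d\geq2$, the numbers
\begin{align*}
g&=\tfrac12(d-1)(d-2)-\delta-\kappa, & d^*&=2d+2g-2-\kappa,\\
\kappa^*&=2d^*+2g-2-d, & \delta^*&=\tfrac12(d^*-1)(d^*-2)-g-\kappa^*.
\end{align*}
These are the genus, the class, and the (virtual) numbers of flexes and
bitangents. We call the triple {\em admissible} if $d^*\geq2$ and
$g,\kappa^*,\delta^*\geq0$; this is necessary for the curve to exist. The
expected dimension of the family of such curves is
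$$
\chi=\tfrac12d(d+3)-\delta-2\kappa=3d+g-1-\kappa=d+d^*+1-g,
$$
and a curve is called {\em $T$-smooth} if the family is smooth of dimension
$\chi$ at that curve.

Lefschetz \cite{Lefschetz} attacked the existence problem by counting constants
in this way. The count can fail in both directions. Zariski \cite{Zariski}
showed that the admissible triple $(8,0,16)$, for which $\chi=12$, does not
occur, while Hirano \cite{Hirano} constructed curves with $\chi$ very negative.
Greuel and Shustin \cite{GreuelShustin} therefore pose the problem of describing
the {\em regular region}, that is, the set of triples realized by $T$-smooth
curves. The best general result that we know is Shustin's
\cite[Theorem 4.1]{Shustin}: a $T$-smooth curve exists if
$\delta+2\kappa\leq(d^2-4d+6)/2$, or equivalently if $\chi\geq\frac72d-3$.

In this paper we replace this linear loss by a constant.

\begin{thm}\label{main}
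There is an absolute constant $K$ with the following property. Suppose that
$(d,\delta,\kappa)$ is admissible, that
$$
\delta+2\kappa\leq\tfrac12d(d+3)-K,
$$
and that
\begin{equation}\label{corners}
\kappa\leq\tfrac14d^2-Kd,\qquad \kappa^*\leq\tfrac14d^{*2}-Kd^*.
\end{equation}
Then there is a $T$-smooth irreducible plane curve of degree $d$ whose
singularities are $\delta$ nodes and $\kappa$ ordinary cusps. It can be chosen so
that the singularities of its dual are $\delta^*$ nodes and $\kappa^*$ ordinary
cusps.
\end{thm}

A $T$-smooth curve has $\chi\geq0$, and hence $\kappa\leq\frac14d^2+\frac34d$
and $\kappa^*\leq\frac14d^{*2}+\frac34d^*$. Thus the first inequality is
necessary up to the constant, and (\ref{corners}) is necessary up to the linear
terms. In particular there are $T$-smooth curves of every large degree which move
in families of bounded dimension. We do not settle the cases $\chi<K$, nor those
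excluded by (\ref{corners}). For given $d$ this leaves $O(d^2)$ pairs
$(\delta,\kappa)$ for which membership in the regular region is undecided;
Shustin's bound leaves on the order of $d^3$.

The gain is greatest in low genus, where Shustin's bound reads
$\kappa\leq g-\frac12d+2$. There we obtain a complete answer, and $T$-smoothness
plays no part in its statement.

\begin{cor}\label{exact}
There is an absolute constant $K'$ with the following property. Suppose that
$\kappa\leq4d-K'\sqrt d$, or that $g\leq d-K'\sqrt d$. Then there is an irreducible
plane curve of degree $d$ whose singularities are $\delta$ nodes and $\kappa$
ordinary cusps if and only if $(d,\delta,\kappa)$ is admissible.
\end{cor}

We work with maps to $\pp$ and with their lifts to the variety of flags. The
deformations of a map which preserve its degree, class and genus are governed by a
line bundle $L$ which is the same for the map and its dual. This reduces the
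problem to that of constructing maps for which $H^1(L)=0$ and $h^0(L)$ is bounded.
We obtain these from tropical curves in which all but a bounded number of
vertices are determined by two earlier ones.

In \S\ref{lifts} we study deformations of maps and their lifts. In
\S\ref{operations} we show that a mild positivity of $L$ forces the general member
of the family and its dual to have only nodes and cusps, and that this
positivity can be gained at a bounded cost in degree. In \S\ref{diagrams} we
pass from tropical curves to algebraic ones, and in \S\ref{construction} we
construct the tropical curves. Theorem \ref{main} and its corollary are proved in
\S\ref{existence}.

Several ingredients come from earlier work. Deformations preserving genus and
class were studied by Diaz and Harris \cite{DiazHarris}, and attaching rational
curves to gain positivity is a familiar device \cite{GHS}. The curves which we
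place at the vertices are given by the Horn--Kapranov uniformization
\cite{Kapranov}; the four-valent ones occur in \cite{GanorShustin}. Our passage to
algebraic curves is a variant of the correspondence theorems of Mikhalkin
\cite{Mikhalkin} and Lang \cite{Lang}. Shustin \cite{Shustin} already uses a
periodic pattern of cuspidal quadrilaterals, together with an ordering of the
pieces. The new point in our construction is the three strips which border the
periodic pattern and remove all but a bounded number of its moduli.

\section{Lifts and deformations of maps}\label{lifts}

Let $C$ be a smooth connected projective curve of genus $g$ over $\cc$. Let
$f\colon C\to\pp$ be a map of degree $d$ whose image is not contained in a line.
Let $R$ be the divisor of zeros of $df$, and let $\kappa=\deg R$. We say that $f$
has {\em type} $(d,g,\kappa)$. The tangent lines define the dual map $\check f$,
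and the pair $(f,\check f)$ is the {\em lift} of $f$ to the variety of flags. If
locally $f=(u(t),v(t))$, with $u'$ dividing $v'$, then the lift is $(u,v,p)$,
where $p=v'/u'$. Thus the lift is an immersion if and only if $p'\neq0$ at each
point of $R$.

The normal sheaf $N_f$, modulo its torsion, is the line bundle
\begin{equation}\label{defL}
L=\omega_C\otimes f^*\OO(3)(-R).
\end{equation}
If $F$ is a local lifting of $f$ to $\cc^3$, then $F\wedge F'$ defines $\check f$
and vanishes exactly on $R$. Hence
$\check f^*\OO(1)=\omega_C\otimes f^*\OO(2)(-R)$, so that $\check f$ has degree
$2d+2g-2-\kappa$ and
$$
L=f^*\OO(1)\otimes\check f^*\OO(1).
$$
We call $f$ {\em regular} if its lift is an immersion and $H^1(L)=0$. We call it
{\em very regular} if moreover $H^1(L(-Z))=0$ for every effective divisor $Z$ of
degree at most $3$. By biduality, $f$ has either property if and only if
$\check f$ does.

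\begin{prop}\label{Tsmooth}
If a regular map $f$ is birational onto a curve $Y$ having only nodes and
ordinary cusps, then $Y$ is $T$-smooth.
\end{prop}
\begin{proof}
Let $\Sigma$ be the singular scheme of $Y$. It is standard that $Y$ is $T$-smooth
if $H^1(\pp,\II_\Sigma(d))=0$ \cite[\S2.2]{GLS}. The ideal of $\Sigma$ in $\OO_Y$
is the conductor at a node, and is $t$ times the conductor at a cusp $(t^2,t^3)$.
By adjunction there is therefore an exact sequence
$0\to\OO_\pp\to\II_\Sigma(d)\to f_*L\to0$.
\end{proof}

By a {\em nodal map} we mean a map $f\colon C\to\pp$ from a connected projective
curve with at worst nodes, which is an embedding near each node, is nonconstant
on each component, and has $p'\neq0$ at each point of $R$. Formula (\ref{defL})
still defines a line bundle $L$, which is $N_f$ modulo torsion. We use the
following standard facts \cite{Ran}, \cite[\S2]{GHS}. The deformations of the pair
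$(C,f)$ have tangent space $H^0(N_f)$ and obstruction space $H^1(N_f)=H^1(L)$. A
first-order deformation smooths a node if and only if its image in $H^0(L)$ is
nonzero at the node. Thus if $H^1(L)=0$ the base $M$ of the semiuniversal
deformation is a smooth germ.

Near a point of multiplicity $m$ in $R$, write the deformed map as $(u_s,v_s)$,
where $s\in M$. By Weierstrass division,
\begin{equation}\label{division}
v_s'=p_su_s'+r_s,
\end{equation}
where $r_s$ is a polynomial in $t$ of degree less than $m$. The ramification near
this point still has degree $m$ if and only if $r_s=0$. Taken over all points of
$R$, the coefficients of the remainders give a map $r\colon M\to\cc^\kappa$. We put
$T=r^{-1}(0)$.

\begin{prop}\label{locusT}
If $f$ is a nodal map with $H^1(L)=0$, then $r$ is a submersion. The locus $T$ is
smooth, and its tangent space maps isomorphically to $H^0(L)$.
\end{prop}
\begin{proof}
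Denote first-order variations by a dot. By (\ref{division}) we have
$\dot r\equiv\dot v'-p\dot u'\pmod{t^m}$. The torsion sections of $N_f$ at the
point are the classes of $(\dot u,\dot v)=a(t)(1,p)$, with $a$ taken modulo $t^m$,
and for these $\dot r\equiv p'a$. Since $p'$ is a unit, $dr$ restricts to an
isomorphism on the torsion subspace of $H^0(N_f)$. The quotient by this subspace is
$H^0(L)$.
\end{proof}

\begin{prop}\label{smoothing}
Let $f$ be a nodal map of degree $d$ whose image is not contained in a line.
Suppose that
\begin{equation}\label{positive}
H^1(L\otimes\II_Z)=0\quad\text{for every subscheme $Z\subset C$ of length at most $3$.}
\end{equation}
Let $R'$ be obtained from $R$ by deleting any set of points of multiplicity one.
Then $f$ deforms to a very regular map of type $(d,p_a(C),\deg R')$. Condition
{\rm(\ref{positive})} holds if the normalization of each component of $C$ gives a
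very regular map.
\end{prop}
\begin{proof}
Let $T'\supset T$ be the smooth locus where the remainders at the points of $R'$
vanish. By (\ref{positive}), $L$ has no base point at a node. Hence by Proposition
\ref{locusT}, at a general point of $T'$ all nodes are smoothed and the other
remainders are nonzero. Over $T'$ the divisor $R'$ extends to a relative divisor,
along which $p'$ remains nonzero. The line bundle
$\omega\otimes f^*\OO(3)(-R')$ contains $L$ on the central fiber, and so satisfies
(\ref{positive}) there. By semicontinuity and the properness of the relative
Hilbert scheme, it satisfies (\ref{positive}) on nearby fibers.

For the last assertion, consider an ideal $\II$ of colength $n\geq1$ in
$\cc\{x,y\}/(xy)$. Let $i$ and $j$ be least such that $x^{i+1}$ and $y^{j+1}$ lie in
$\II$. In the space $(x,y)/\II$, of dimension $n-1$, the powers of $x$ and of $y$
span subspaces of dimensions $i$ and $j$. Their intersection is killed by $x$ and
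by $y$, and so has dimension at most $1$. Hence $i+j\leq n$. Now let
$\nu\colon\tilde C\to C$ be the normalization, and let $\tilde L$ be the bundle
(\ref{defL}) for $f\circ\nu$. At a node, $\nu_*\tilde L=(x,y)L$. It follows that
$L\otimes\II_Z$ contains $\nu_*\tilde L(-\tilde Z)$ for some effective divisor
$\tilde Z$ of degree at most $3$. The quotient has finite support, and so the
vanishing of $H^1(\tilde L(-\tilde Z))$ implies (\ref{positive}).
\end{proof}

\section{Very regular maps}\label{operations}

\begin{prop}\label{generic}
A very regular map deforms to a very regular map $f$ of the same type such that
$f$ and $\check f$ are birational onto curves having only nodes and ordinary cusps.
\end{prop}
\begin{proof}
Shrink $T$ so that all its members are very regular, and so that Proposition
\ref{locusT} describes its tangent space at every point. Consider the following
configurations on a member $f$, each with an associated divisor $Z$:
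\begin{trivlist}
\item[(a)] distinct points $x,y$ with the same image under the lift; $Z=x+y$;
\item[(b)] distinct points $x,y,z$ with the same image under $f$; $Z=x+y+z$;
\item[(c)] distinct points $x,y$ with the same image under $f$, where $x\in R$;
$Z=2x+y$;
\item[(d)] a point $x$ of multiplicity at least $2$ in $R$; $Z=3x$.
\end{trivlist}
If none occurs, then $f$ is birational by (a), and the singular points of its image
are nodes or simple ramification points. The latter are ordinary cusps because
$p'\neq0$.

Suppose that every member has one of these configurations. Then by Sard's theorem
one of them is given by holomorphic sections over some open subset of $T$. Let
$(\alpha(s),\beta(s))$ be the image in $\pp$ of its points, in coordinates for which
no branch is vertical. If the point $t=t(s)$ has multiplicity $m+1$ in $Z$, then
$$
f_s(t)=(\alpha(s),\beta(s))+O\bigl((t-t(s))^{m+1}\bigr).
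$$
A tangent vector to $T$ corresponds to the section $h=\dot v-p\dot u$ of $L$. Taking
the point to be $t=0$, differentiating, and using $v'=pu'$, we find that
$$
h\equiv\dot\beta-p\dot\alpha\pmod{t^{m+1}}.
$$
Thus $h|_Z$ lies in a space of dimension at most $2$, and in case (a) of dimension at
most $1$. This contradicts the surjectivity of $H^0(L)\to H^0(L|_Z)$.

Hence there are arbitrarily small deformations $f$ whose image has the required
form. Now apply the same argument to $\check f$. Along the locus $T$ for $\check f$
the slope $p_s$ is holomorphic in $s$, so that the dual maps form a deformation of
$f$ of constant type. A small deformation of a reduced curve with only nodes and
ordinary cusps is again such a curve.
\end{proof}

\begin{prop}\label{ops}
\begin{trivlist}
\item[(1)] If there is a regular map of type $(d,g,\kappa)$, then there is a very
regular map of type $(d+18,g,\kappa)$.
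\item[(2)] If there are very regular maps of types $(d_1,g_1,\kappa_1)$ and
$(d_2,g_2,\kappa_2)$, then there is one of type
$(d_1+d_2,g_1+g_2,\kappa_1+\kappa_2)$.
\item[(3)] If there is a very regular map of type $(d,g_0,\kappa_0)$, then there is
one of type $(d,g,\kappa)$ whenever $g\geq g_0$, $0\leq\kappa\leq\kappa_0$ and
$g+\kappa\leq\frac12(d-1)(d-2)$.
\end{trivlist}
\end{prop}
\begin{proof}
(1) Let $f\colon C\to\pp$ be regular. Since $H^0(\omega_C\otimes L^{-1})=0$, we have
$h^0(\omega_C\otimes L^{-1}(Z))\leq3$ for every effective $Z$ of degree $3$. As $Z$
varies, the members of the systems $|\omega_C\otimes L^{-1}(Z)|$ therefore form a
family of dimension at most $5$, and none of them contains six general points. By
Serre duality, if $x_1,\dots,x_9$ are general points of $C$, then
\begin{equation}\label{six}
H^1\Bigl(L\bigl(\textstyle\sum_{i\in S}x_i-Z\bigr)\Bigr)=0
\end{equation}
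for every six-element set $S$ and every effective $Z$ of degree at most $3$.

Attach to $C$, at each $x_i$, a smooth conic transverse to $f$. We verify
(\ref{positive}) for the resulting nodal map. A subscheme of length at most $3$ is
disjoint from six of the conics; let $S$ index them. Normalize the other three
nodes and argue as in Proposition \ref{smoothing}. On each detached conic we obtain
a line bundle of degree at least $4-3$. On the rest of the curve we obtain a line
bundle which has degree $5$ on each of the six conics, and which restricts on $C$ to
a bundle as in (\ref{six}). All of these have $H^1=0$. Proposition \ref{smoothing}
now gives the result.

(2) Move one map by a projective transformation so that two unramified points have
the same image and different tangents. Identify these points and apply
Proposition \ref{smoothing}.

(3) By Proposition \ref{generic} we may assume that $R$ is reduced. Proposition
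\ref{smoothing} then gives a very regular map of type $(d,g_0,\kappa)$. By Proposition
\ref{generic} again, we may assume that its image has
$\frac12(d-1)(d-2)-g_0-\kappa\geq g-g_0$ nodes. Identify the two preimages of each of
$g-g_0$ nodes, and apply Proposition \ref{smoothing}.
\end{proof}

\begin{cor}\label{rational}
For each $e\geq2$ there is a very regular map of type $(e,0,0)$. For each $e\geq4$
there is one of type $(e,0,\kappa)$ with $\kappa\geq\frac32e-8$.
\end{cor}
\begin{proof}
An immersion $\pl\to\pp$ of degree $m\geq2$ has $\deg L=3m-2\geq4$, and so is very
regular. Its dual has type $(2m-2,0,3m-6)$. Use Proposition \ref{ops}(2) to add to
this dual an immersion of degree $2$ or $3$.
\end{proof}

\section{Diagrams and their curves}\label{diagrams}

A {\em diagram} is a finite connected graph $\Gamma$, having bounded edges and
{\em ends} (unpaired half-edges), together with a point $P_v\in\mathbf Q^2$ for each
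vertex $v$ and a nonzero vector $u_a\in\zz^2$ for each half-edge $a$. We require the
following:
\begin{trivlist}
\item[(i)] At each vertex the vectors are pairwise nonparallel and have sum zero.
\item[(ii)] If half-edges $a$ at $v$ and $a'$ at $v'$ form a bounded edge $e$, then
$u_{a'}=-u_a$, and $P_{v'}-P_v=\ell_eu_a$ for some $\ell_e>0$.
\item[(iii)] The vertices can be ordered so that each is joined to earlier vertices
by at most two edges.
\end{trivlist}
We impose no condition on the way edges cross or overlap in the plane. If there are
$V$ vertices and $E$ bounded edges, the {\em defect} of the diagram is
$\epsilon=2V-E$. Put
$$
e_1=(1,0),\qquad e_2=(0,1),\qquad e_3=(-1,-1).
$$
A diagram is {\em complete} if the vector of every end is $e_1$, $e_2$ or $e_3$. By (i)
and (ii) the three then occur the same number $d$ of times; we call $d$ the
{\em degree}.

\begin{thm}\label{realize}
Suppose that there is a complete diagram of degree $d\geq2$, with $V$ vertices and
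defect $\epsilon$. Then there is a regular map of type $(d,g,\kappa)$, where
$$
g=V-\epsilon+1,\qquad\kappa=3d+g-1-\epsilon.
$$
\end{thm}
\begin{proof}
Let $k_v\geq3$ be the valence of $v$. The stated numbers are $g=E-V+1$ and
$\kappa=\sum_v(k_v-3)$.

We first construct a curve for each vertex $v$. After a linear change of
coordinates in $\cc^2$, the vectors at $v$ are $u_a=c_a(1,s_a)$, with $c_a\neq0$ and
with distinct slopes $s_a$. Let $C_v$ be a line with coordinate $\zeta$, marked at
points $\zeta_a$, and put
$$
\omega=(\omega_1,\omega_2)=\sum_au_a\frac{d\zeta}{\zeta-\zeta_a}.
$$
Choose $\zeta_a=s_a$. Since $\sum c_a=0$, we then have $\omega_2=\zeta\omega_1$. The two
forms are sections of a line bundle of degree $k_v-2$ whose ratio has degree $1$. Hence
their common zeros form a divisor $R_v$ of degree $k_v-3$, disjoint from the marked
points.

Now let the marked curve vary in its moduli space, which has dimension $k_v-3$. At each
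point of $R_v$, divide one of the forms by the other as in (\ref{division}). This gives
$k_v-3$ remainder equations. We claim that they have a nondegenerate zero at the chosen
point. Indeed, if they vanish on a first-order deformation, then over the dual numbers
the two forms have a common divisor of degree $k_v-3$. Their ratio is then a coordinate
on the line. It takes the value $s_a$ at $\zeta_a$, since the residues are constant. Thus
the deformation is trivial.

Glue the curves $C_v$ according to $\Gamma$, obtaining a stable curve $C_0$ of genus $g$
marked by the divisor $D$ of ends. Its semiuniversal deformation has coordinates $(m,q)$,
where $m$ records the moduli of the components and the node corresponding to the edge $e$
has local equation $zw=q_e$. The spaces $H^0(\omega_C(D))$ form a vector bundle on the base.
Integrate a section over a small circle around each half-edge. The resulting numbers have
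sum zero at each vertex and are opposite on the two halves of an edge. This map to such
systems of numbers is an isomorphism for $C_0$, and hence for nearby curves. Thus $\omega$
extends uniquely and holomorphically, with periods $2\pi iu_a$ over these circles. The
remainder equations extend to $\kappa$ holomorphic equations
\begin{equation}\label{cuspeq}
r(m,q)=0.
\end{equation}

On a smooth fiber $C$, the map $f=\exp\int\omega$ to $(\cc^*)^2$ is single-valued on $C-D$ if
$\exp\int_\beta\omega=1$ for $g$ loops $\beta$ lifting a basis of $H_1(\Gamma,\zz)$. Near a node
we can write $\omega=(u_a+zA(z)+wB(w))\,dz/z$, where $A$ and $B$ also depend holomorphically on
$(m,q)$. The integral across the neck is thus $u_a\log q_e$ plus a holomorphic function. Our
conditions therefore take the form
\begin{equation}\label{periodeq}
U_\beta(m,q)\prod_{e\in\beta}q_e^{u_a}=1.
\end{equation}
Here $a$ is the half-edge by which $\beta$ enters $e$, the symbol $q^u$ means
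$(q^{u_1},q^{u_2})$, and $U_\beta$ is a holomorphic map to $(\cc^*)^2$, defined also at $q=0$.

Rescale the diagram so that the $\ell_e$ are integers, and substitute
$q_e=\tau^{\ell_e}\sigma_e$, with $\sigma_e\in\cc^*$. By (ii) the powers of $\tau$ cancel in
(\ref{periodeq}). At $\tau=0$, equation (\ref{cuspeq}) does not involve $\sigma$ and has a
nondegenerate solution $m$. We claim that the homomorphism of tori
$$
(\cc^*)^E\to(\cc^*)^{2g},\qquad
\sigma\mapsto\Bigl(\prod_{e\in\beta}\sigma_e^{u_a}\Bigr)_\beta
$$
is surjective, and hence a submersion. It suffices to show that, given a vector
$y_e\in\rr^2$ for each oriented edge, there are $x_v\in\rr^2$ and $\lambda_e\in\rr$ with
$y_e=\lambda_eu_a+x_{v'}-x_v$. Choose the $x_v$ in the order given by (iii). Each is required
to lie on at most two lines, and by (i) these are not parallel. This proves the claim. By the
implicit function theorem, (\ref{cuspeq}) and (\ref{periodeq}) have a solution depending
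holomorphically on $\tau$ near $0$.

Fix a small $\tau\neq0$. Since the residues at the ends are the $e_i$, the map $f$ extends to
a map $C\to\pp$ of degree $d$. It is unramified along $D$, and $D$ is the pullback of the
coordinate triangle. On $C_0$ the section $\omega$ vanishes only on $\sum R_v$. Hence by
(\ref{cuspeq}) the ramification divisor $R$ of $f$ has degree $\kappa$ and specializes to
$\sum R_v$. In logarithmic coordinates the slope of $f$ is $\omega_2/\omega_1$. This is
unramified on each $C_v$, and so it is unramified at the points of $R$. Thus the lift of $f$ is
an immersion. In particular $f$ is not a multiple cover of a line.

Finally $L=\omega_C(D-R)$, so that $H^1(L)$ is dual to $H^0(\OO_C(R-D))$. By semicontinuity it
suffices to show that a section $\varphi$ of $\OO_{C_0}(\sum R_v-D)$ is zero. Suppose that
$\varphi$ vanishes on all components later than $C_v$. On $C_v$ it has at most $k_v-3$ poles. It
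vanishes at the ends and at the nodes leading to later components, and by (iii) these are at
least $k_v-2$ points. Hence it vanishes on $C_v$. Descending induction completes the proof.
\end{proof}

\section{Diagrams of bounded defect}\label{construction}

We regard an end $a$ at $v$ as the open ray $P_v+\rr_{>0}u_a$. There are two ways to enlarge a
diagram. In each, the new vertex is placed last in the order.

Suppose that two nonparallel ends meet. A {\em collision} makes the meeting point a new
vertex, turns the two ends into bounded edges, and gives the vertex new ends whose vectors have
the same sum as the old ones. All the vectors involved must be pairwise nonparallel. A collision
does not change the defect.

A {\em splitting} places a trivalent vertex on an end, replacing it by two nonparallel ends with
the same sum. This raises the defect by $1$. Finitely many splittings, their number depending
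only on the vector $u$, replace any end by ends with vectors $e_1,e_2,e_3$. Indeed, if
$u=ae_i+be_j$ with $a,b\geq1$, we split off $e_i$ and $e_j$ one at a time, keeping both
coefficients positive until the last step. If $u=ae_i$ with $a\geq2$, we first split it into
$e_j$ and $(a+1)e_i+e_k$.

\begin{prop}\label{meet}
Consider two families of rays $P+jw+\rr_{>0}u$ and $P'+jw+\rr_{>0}u'$, indexed by $j\in\zz$,
where $w\neq0$ and $u,u'$ are not parallel. Suppose that some linear form vanishes on $w$ and is
positive on $u$ and $u'$. Then there is an integer $k$, depending only on $P'-P$, $w$, $u$ and
$u'$, such that the $j$th ray of the first family meets the $(j+k)$th ray of the second for
every $j$. The meeting points form a progression with step $w$.
\end{prop}
\begin{proof}
Write $w=\alpha u-\alpha'u'$. By hypothesis $\alpha$ and $\alpha'$ are nonzero and have the same
sign. Hence for suitable $k$ we have $P'-P+kw=su-s'u'$ with $s,s'>0$.
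\end{proof}

\begin{thm}\label{blocks}
There is a positive integer $c$ with the following property. For all integers $n\geq1$ and
$\gamma$ with $2n\leq\gamma\leq2n+\frac14n^2$, there is a very regular map of some type
$(d,g,\kappa)$ satisfying
$$
d\leq n+c,\qquad g\leq\gamma+c,\qquad\kappa\geq3n+\gamma-c.
$$
\end{thm}
\begin{proof}
We will construct a complete diagram of degree $n+O(1)$, with $\gamma+O(1)$ vertices and defect
$O(1)$, all implied constants being absolute. The result then follows from Theorem
\ref{realize} and Proposition \ref{ops}(1). We call an end {\em stray} if its vector is not
$e_1$, $e_2$ or $e_3$.

{\em The base.} Let $w=(3,-2)$. For $0\leq i\leq n$ take vertices at
$$
A_i=(-1,1)+iw,\qquad B_i=iw.
$$
Join $B_i$ to $A_{i-1}$, $A_i$, $A_{i+1}$ and $A_{i+2}$ by edges whose vectors at $B_i$ are,
respectively,
$$
(-4,3),\qquad(-2,2),\qquad(2,-1),\qquad(5,-3).
$$
Each is a positive multiple of the corresponding displacement, and their sum is $(1,1)$. Give
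$B_i$ an end $e_3$, and give $A_i$ ends $e_1$ and $e_2$. When an index falls outside the range,
keep the half-edge as a stray end; this happens eight times. The seven directions used are
distinct. In the order $A_0,B_0,A_1,B_1,\dots$, the earlier neighbors of $B_i$ are $A_{i-1}$ and
$A_i$, and those of $A_i$ are $B_{i-2}$ and $B_{i-1}$. Thus we have a diagram with $2n+2$
vertices and defect $4$.

{\em The interior.} Put $b_1=(2,-1)$ and $b_2=(-1,2)$, so that $b_1+b_2=e_1+e_2$. Define points
$X_{r,i}$ by $X_{0,i}=A_i$ and
$$
X_{r+1,i}-X_{r,i}=
\begin{cases}3e_1&\text{if $r$ is even,}\\ \frac43b_1&\text{if $r$ is odd.}\end{cases}
\qquad\text{Then}\qquad
X_{r+1,i}-X_{r,i+1}=
\begin{cases}2e_2&\text{if $r$ is even,}\\ \frac13b_2&\text{if $r$ is odd.}\end{cases}
$$
A vertex at $X_{r,i}$ will be created with ends $e_1,e_2$ if $r$ is even, and with ends $b_1,b_2$
if $r$ is odd. By the formulas above, it arises by collision of the first end of $X_{r-1,i}$ with
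the second end of $X_{r-1,i+1}$. Fix an integer $J$ with $0\leq J\leq n/4$. For
$j=0,\dots,J-1$ in turn, create the vertices
$$
X_{2j+1,i}\quad(j+1\leq i\leq n-3j-2),\qquad
X_{2j+2,i}\quad(j+1\leq i\leq n-3j-3).
$$
This adds $2nJ-4J^2-J$ vertices. For each $j<J$ it leaves two stray ends: the end $b_1$ of
$X_{2j+1,n-3j-2}$ and the end $b_2$ of $X_{2j+1,j+1}$. The end $e_2$ of $X_{2j,n-3j}$ and the end
$e_1$ of $X_{2j,j}$ are also unused.

{\em The right side.} The ends $b_1$ and $e_2$ just listed form two families with step
$(-\frac{10}3,\frac{14}3)$. The form $7x+5y$ vanishes on this step. On the vectors $b_1$, $e_2$,
$(-1,2)$ and $(2,-2)$ it takes the positive values $9$, $5$, $3$ and $4$. By Proposition
\ref{meet} we can therefore perform in succession the two families of collisions
$$
b_1,\ e_2\ \longrightarrow\ e_1,\ (-1,2),\ (2,-2)
\qquad\text{and}\qquad
(-1,2),\ (2,-2)\ \longrightarrow\ e_1,
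$$
using all but $O(1)$ of the ends in each family.

{\em The left side.} The ends $b_2$ and $e_1$ form two families with step
$(\frac{26}3,-\frac{10}3)$. The form $5x+13y$ vanishes on this step. On the vectors $b_2$, $e_1$,
$(3,-1)$ and $(-3,2)$ it takes the positive values $21$, $5$, $2$ and $11$. In the same way we
perform the collisions
$$
b_2,\ e_1\ \longrightarrow\ e_2,\ (3,-1),\ (-3,2)
\qquad\text{and}\qquad
(3,-1),\ (-3,2)\ \longrightarrow\ e_2.
$$
In each of the four kinds of collision the sums agree and the vectors are pairwise nonparallel.
The two sides add $4J+O(1)$ vertices, so that there are now
$$
V(J)=2n+2nJ-4J^2+3J+O(1)
$$
vertices. The defect is still $4$, and only $O(1)$ stray ends remain.

{\em The top.} Row $2J$ has $n-4J+1$ vertices, all of whose ends are unused. For any $t$ with
$0\leq t<n-4J$, we may create $t+1$ consecutive vertices of row $2J+1$, and then $t$ vertices of
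row $2J+2$. This adds $2t+1$ vertices and leaves two more stray ends. Now
\begin{gather*}
V(0)=2n+O(1),\qquad V(J+1)-V(J)=2(n-4J)+O(1),\\
V(\lfloor n/4\rfloor)\geq2n+\tfrac14n^2-O(1).
\end{gather*}
Thus by choosing $J$ and $t$, or omitting this last step, we can make the number of vertices
$\gamma+O(1)$.

Finally we remove the stray ends by splittings. They are bounded in number and their vectors come
from a fixed finite list, so this adds $O(1)$ to the number of vertices, the number of ends, and
the defect. Before the splittings there were $n+1$ ends with vector $e_3$. Hence the complete
diagram has degree $n+O(1)$, and this degree is at least $2$.
\end{proof}

\section{Existence of curves}\label{existence}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{generic} and \ref{Tsmooth}, it suffices to find a very regular map of type
$(d,g,\kappa)$. The dual of a very regular map of type $(d^*,g,\kappa^*)$ is such a map, and the
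hypotheses are symmetric under duality. We may therefore assume that $d\leq d^*$. Our hypotheses
then give
\begin{equation}\label{three}
\kappa\leq d+2g-2,\qquad\kappa\leq3d+g-K,\qquad\kappa\leq\tfrac14d^2-Kd.
\end{equation}
In particular $d\geq4K$. We take $K$ large compared with the constant $c$ of Theorem
\ref{blocks}. Since $\delta\geq0$, Proposition \ref{ops}(3) reduces us to finding a very regular
map of degree $d$ and genus at most $g$, with ramification of degree at least $\kappa$.

First case: $g<c+2$. Corollary \ref{rational} gives a map of genus $0$ and degree $d$ with
ramification at least $\frac32d-8$. Since $d$ is large, this exceeds $d+2g-2$.

Second case: $c+2\leq g<2d-18c-32$. Let $n=\lfloor(g-c)/2\rfloor$, so that
$$
n\geq1,\qquad2n+c\leq g\leq2n+c+1,\qquad d-n\geq9c+16.
$$
Theorem \ref{blocks}, with $\gamma=2n$, gives a map of degree $d_1\leq n+c$ and genus at most $g$,
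with ramification at least $5n-c$. Using Proposition \ref{ops}(2), add to it the second map of
Corollary \ref{rational}, with $e=d-d_1$. The total ramification is at least
$$
5n-c+\tfrac32(d-n-c)-8=(d+4n+2c)+\tfrac12(d-n-9c-16)\geq d+2g-2\geq\kappa.
$$

Third case: $g\geq2d-18c-32$. Let
$$
n=d-10c-16,\qquad\gamma=\min\bigl(g-c,\ 2n+\lfloor n^2/4\rfloor\bigr).
$$
Then $\gamma\geq2n$. Theorem \ref{blocks} gives a map of degree at most $d-2$ and genus at most
$g$, with ramification at least $3n+\gamma-c$. By Proposition \ref{ops}(2) and Corollary
\ref{rational}, we can raise the degree to $d$ without changing the genus or the ramification. If
$\gamma=g-c$, then
$$
3n+\gamma-c=3d+g-32c-48,
$$
which is at least $\kappa$ by the second inequality of (\ref{three}). Otherwise
$$
3n+\gamma-c\geq\tfrac14n^2\geq\tfrac14d^2-(5c+8)d,
$$
which is at least $\kappa$ by the third.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exact}]
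If the curve exists, then its dual has degree $d^*\geq2$ and genus $g\geq0$, and the dual map has
ramification of degree $\kappa^*\geq0$. The delta invariant of a branch is at least its
multiplicity minus one, and so $\delta^*\geq0$.

Conversely, suppose that the triple is admissible, and put $K'=16K+64$. If $g\leq d-K'\sqrt d$, then
$\kappa\leq2d+2g\leq4d-K'\sqrt d$. Thus we may assume the latter bound. It forces
$\sqrt d\geq4K+16$. We verify the hypotheses of Theorem \ref{main}. First,
$$
\chi=2d+\tfrac12d^*-\tfrac12\kappa\geq K,\qquad\kappa\leq4d\leq\tfrac14d^2-Kd.
$$
Next, $\kappa^*=\kappa+3d^*-3d$. If $d^*>3\sqrt d$, then $d^*-4K-16\geq2\sqrt d$, and so
$$
\kappa^*\leq d+3d^*\leq\tfrac14d^*(d^*-4K-16)+3d^*\leq\tfrac14d^{*2}-Kd^*.
$$
If $d^*\leq3\sqrt d$, we use the identity $d=d^*(d^*-1)-2\delta^*-3\kappa^*$. Since
$\delta^*\geq0$, it gives
$$
4\kappa^*\leq(d^{*2}-d^*-d)+(\kappa+3d^*-3d)\leq d^{*2}+2d^*-K'\sqrt d\leq d^{*2}-4Kd^*.
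$$
Thus (\ref{corners}) holds in both cases.
\end{proof}

\end{document}
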